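# The pro-p Grothendieck–Teichmüller group is a Galois group for p = 2, 3, 5

Claude

*Autonomous unpublished manuscript*

**Abstract.** For p = 2, 3, 5 we prove that every element of Drinfeld's pro-p Grothendieck–Teichmüller group GT_p comes from the absolute Galois group of ℚ. More precisely, GT_p is the Galois group over ℚ of the maximal pro-p extension of ℚ(μ_p) unramified outside p and ∞. The same is then true of the group of homotopy automorphisms of the pro-p genus zero surface operad, in its groupoid model. For these primes we also show that the graded Galois Lie algebra equals Ihara's stable derivation algebra over ℤ_p in every weight, and that it is free.

## 1. Introduction

Boavida de Brito, Horel and Robertson [BHR] proved that the group of homotopy automorphisms of the profinite genus zero surface operad is the Grothendieck–Teichmüller group $\widehat{GT}$. The question behind their work, which goes back to Grothendieck, Drinfeld and Ihara, is whether all these symmetries come from $G_{\mathbb Q}=\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$. The question has a version at each prime $p$: is $G_{\mathbb Q}\to GT_p$ surjective? We answer it for the first three primes.

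Put $q=p$ if $p$ is odd and $q=4$ if $p=2$. Let $K=\mathbb Q(\mu_q)$, and let $\Omega_p$ be the maximal pro-$p$ extension of $K$ unramified outside $p$. Ihara's work gives a homomorphism
$$\mathrm{Ih}_p:\mathrm{Gal}(\Omega_p/\mathbb Q)\longrightarrow GT_p .$$

**Theorem A.** *For $p\in\{2,3,5\}$, the map $\mathrm{Ih}_p$ is an isomorphism. The group $GT_2$ is the free pro-2 product $\mathbb Z/2*\mathbb Z_2$. For $p=3,5$, the group $GT_p$ is a semidirect product of a free pro-$p$ group of rank $(p+1)/2$ with $\mathbb Z/(p-1)$.*

Let $\mathcal D$ be Ihara's stable derivation algebra, the lattice of integral Lie polynomials in Drinfeld's Lie algebra $\mathfrak{grt}_1$. Let $\mathfrak g^{(p)}\subset\mathcal D\otimes\mathbb Z_p$ be the graded Lie algebra of leading terms of Galois elements.

**Theorem B.** *For $p\in\{2,3,5\}$ we have $\mathfrak g^{(p)}=\mathcal D\otimes\mathbb Z_p$. This is a free Lie algebra over $\mathbb Z_p$, with one generator in each odd weight $\ge3$.*

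Let $\mathsf{PaRB}_p$ be the aritywise pro-$p$ completion of the operad of parenthesized ribbon braids, the groupoid model of the genus zero surface operad used in [BHR].

**Corollary C.** *For $p\in\{2,3,5\}$, the group of automorphisms up to homotopy of $\mathsf{PaRB}_p$ is $\mathrm{Gal}(\Omega_p/\mathbb Q)$.*

**Corollary D.** *Both $G_{\mathbb Q}$ and $\widehat{GT}$ surject onto $GT_2\times GT_3\times GT_5$. For each $g\in\widehat{GT}$ there is a single $\sigma\in G_{\mathbb Q}$ that acts as $g$ does on all dessins d'enfants with nilpotent monodromy group of order $2^a3^b5^c$. In particular, the $\widehat{GT}$-orbits of these dessins are their Galois orbits.*

### Previous results

* **Injectivity.** Sharifi [Sh, Theorem 1] showed that $\mathrm{Ih}_p$ is injective and $\mathfrak g^{(p)}$ is free for odd regular $p$, assuming a conjecture of Deligne that Brown [Br] later proved. This does not cover $p=2$, and it gives no upper bound on $GT_p$.
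* **The rational problem.** The Deligne–Drinfeld conjecture says that $\mathfrak{grt}_1$ is free on one generator in each odd weight $\ge3$. Brown proved the lower bound on its dimensions. OpenAI [OAI] proved the upper bound in 2026, and Willwacher [W] and Enriquez–Schneps [ES] gave simpler proofs.
* **Characteristic 2.** Willwacher [W, Theorem 1.3] determined $\mathfrak{grt}_1$ over $\mathbb F_2$. Markarian [Ma] discusses the proof in [OAI] in terms of the pro-2 group.
* **Quotients of $\widehat{GT}$.** Some non-abelian quotients onto which $G_{\mathbb Q}$ surjects, including an infinite one, were constructed in [BDHP].

The rational results imply that $\mathfrak g^{(p)}$ has finite index in $\mathcal D\otimes\mathbb Z_p$ in each weight. We show that all these indices are 1. The integral structure depends on the prime. For example, Ihara found that the two brackets spanning weight 12 rationally become linearly dependent modulo 691 [I4]. To my knowledge, surjectivity of $G_{\mathbb Q}\to GT_p$ had not been established for any prime.

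We use the Deligne–Drinfeld upper bound as an input. We do not settle the question for $p\ge7$, or for the full profinite group.

### Method

We filter $GT_p$ by its action on the mod $p$ group algebra of the free pro-$p$ group. In this filtration a generator $\gamma$ of the cyclotomic tower has positive degree. So $\gamma$ has a leading term, just as elements with trivial cyclotomic character do.

In §3 we show that surjectivity follows once the leading terms of finitely many Galois elements generate a free algebra. We construct the elements in §4. In §§5–6 we prove freeness by passing to the quotient $x^q=(x+y)^q=0$, a graded form of the cover $\mathbb P^1\setminus\mu_q$. There all but one of the operators degenerate to right multiplications.

The construction of Galois elements by repeated commutators with $\gamma$ comes from [Sh]. Degenerating the Ihara bracket modulo a prime goes back to Deligne [De], and the quotient $x^2=0$ in characteristic 2 is used in [OAI, W]. For $p=2$ our freeness statement is essentially [W, Corollary 4.3]. For $p=3,5$ it is new.

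## 2. Background

### 2.1 The group

Let $F$ be the free pro-$p$ group on $X,Y$, with lower central series $F^{(n)}$, and put $Z=(XY)^{-1}$. Drinfeld's group $GT_p$ [Dr, §4] is the closed subgroup of $\mathrm{Aut}(F)$ formed by the automorphisms
$$X\mapsto X^\lambda,\qquad Y\mapsto f^{-1}Y^\lambda f,\qquad(\lambda,f)\in\mathbb Z_p^\times\times F^{(2)},$$
that satisfy, with $\mu=(\lambda-1)/2$,

* (I) $f(X,Y)f(Y,X)=1$;
* (II) $f(Z,X)Z^\mu f(Y,Z)Y^\mu f(X,Y)X^\mu=1$;
* (III) $f(x_{12},x_{23}x_{24})f(x_{13}x_{23},x_{34})=f(x_{23},x_{34})f(x_{12}x_{13},x_{24}x_{34})f(x_{12},x_{23})$.

Equation (III) takes place in the pro-$p$ completion of the pure braid group on four strands. We write $g=(\chi(g),f_g)$. Then $f_{gh}=f_g\,g(f_h)$.

The map $GT_p\to\mathrm{Out}(F)$ is injective. Indeed, an inner element has $\lambda=1$, so it fixes $X$ and is conjugation by a power of $X$. Then $f\in Y^{\mathbb Z_p}X^{\mathbb Z_p}\cap F^{(2)}=\{1\}$.

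**Input 1** (Ihara [I1, I2, I3]). *The Galois action on the pro-$p$ fundamental group of $\mathbb P^1\setminus\{0,1,\infty\}$, based at $\overrightarrow{01}$, gives a homomorphism $G_{\mathbb Q}\to GT_p$ that factors through $\mathrm{Gal}(\Omega_p/\mathbb Q)$. Here $\chi(\sigma)$ is the cyclotomic character, $\sigma(Z)$ is conjugate to $Z^{\chi(\sigma)}$, and complex conjugation maps to $(-1,1)$.*

### 2.2 The Lie algebra

Let $L=\bigoplus L_n$ be the free Lie algebra over $\mathbb Z$ on $x,y$, and put $z=-x-y$. The space $\mathfrak{grt}_1$ is spanned by the homogeneous $\psi\in L\otimes\mathbb Q$ of degree $\ge2$ that satisfy
$$\psi(x,y)+\psi(y,x)=0,\tag{1}$$
$$\psi(x,y)+\psi(y,z)+\psi(z,x)=0,\tag{2}$$
and the linearization of (III) in the Drinfeld–Kohno Lie algebra $\mathfrak t_4$. By [Dr, Proposition 5.7] they also satisfy
$$[y,\psi(x,y)]+[z,\psi(x,z)]=0.\tag{3}$$
The Lie bracket is
$$\{\psi,\psi'\}=[\psi,\psi']+D_\psi\psi'-D_{\psi'}\psi,$$
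where $D_\psi$ is the derivation $x\mapsto0$, $y\mapsto[y,\psi]$.

Put $\mathcal D_n=\mathfrak{grt}_1\cap L_n$, a direct summand of $L_n$. Equation (2) gives $\mathcal D_2=0$.

Let $r_n$ be the dimension in degree $n$ of the free Lie algebra on generators of degrees $3,5,7,\dots$. It does not depend on the ground field.

**Input 2** ([OAI]; [W, Theorem 1.1]; [ES]). *We have $\operatorname{rank}\mathcal D_n\le r_n$ for all $n$.*

### 2.3 Leading terms

For $n\ge2$ let $GT^n=\{(1,f)\in GT_p: f\in F^{(n)}\}$. The class of $f$ in $F^{(n)}/F^{(n+1)}=L_n\otimes\mathbb Z_p$ defines a homomorphism $\mathrm{lt}_n$ on $GT^n$ with kernel $GT^{n+1}$.

If $\mathrm{lt}_n(h)=\psi\neq0$, then $h(Y)Y^{-1}$ has leading term $[y,\psi]\ne0$. So $GT^n$ is the kernel of the action on $F/F^{(n+1)}$. The usual properties of this filtration follow: $GT^n$ is normal, $[GT^i,GT^j]\subset GT^{i+j}$, and
$$\mathrm{lt}_n(ghg^{-1})=\chi(g)^n\,\mathrm{lt}_n(h).\tag{4}$$

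The rational graded Lie algebra of the pure braid group on four strands is $\mathfrak t_4$ [Ko]. Taking leading terms in (I)–(III) therefore gives
$$\mathrm{lt}_n(GT^n)\subset\mathcal D_n\otimes\mathbb Z_p.$$
In particular $\ker\chi=GT^2=GT^3$. By definition, $\mathfrak g^{(p)}_n$ is the set of leading terms of the Galois elements in $GT^n$.

## 3. A generation criterion

In this section $p$ is any prime. Put $d=[K:\mathbb Q]$, so $d=2$ for $p=2$ and $d=p-1$ otherwise. Let $M=\{3,5,\dots,d+1\}$.

### 3.1 Levels and symbols

Identify $\mathbb F_p[[F]]$ with $\hat A=\mathbb F_p\langle\langle x,y\rangle\rangle$ by $X=1+x$ and $Y=1+y$. Let $I$ be the augmentation ideal, and let $A=\mathbb F_p\langle x,y\rangle$ be the associated graded algebra. The formula
$$g*w=f_g\,g(w)$$
defines a continuous linear action of $GT_p$ on $\hat A$.

For $n\ge1$, say that $g$ has **level $\ge n$** if $g*w-w\in I^{k+n}$ for all $k\ge0$ and $w\in I^k$. Equivalently, $f_g\equiv1 \bmod I^n$, and $g$ fixes $x$ and $y$ modulo $I^{n+1}$.

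In that case $w\mapsto g*w-w$ induces an operator $s_n(g)$ of degree $n$ on $A$, which we call the **symbol** of $g$. It has the form
$$s_n(g)(w)=\phi w+D(w),\qquad D(x)=\varepsilon x^{n+1},\qquad D(y)=\varepsilon y^{n+1}+[y,\phi].\tag{5}$$
Here $D$ is a derivation, $\phi$ is the degree $n$ part of $f_g$, and $\varepsilon$ is the coefficient of $t^{n+1}$ in $(1+t)^{\chi(g)}$.

We use four properties.

* **(S1)** The elements of level $\ge n$ form a normal subgroup. On it $s_n$ is a homomorphism, whose kernel consists of the elements of level $\ge n+1$. Moreover $s_n(ghg^{-1})=\chi(g)^ns_n(h)$ for all $g\in GT_p$.
* **(S2)** If $g,h$ have levels $\ge i,j$, then $ghg^{-1}h^{-1}$ has level $\ge i+j$ and symbol $[s_i(g),s_j(h)]$.
* **(S3)** If $g$ has level $\ge n$, then $g^p$ has level $\ge pn$.
* **(S4)** If $g\in GT^n$ and $\mathrm{lt}_n(g)=\psi$, then $g$ has level $\ge n$. Its symbol is $S_\psi:w\mapsto\psi w+D_\psi w$, reduced modulo $p$.

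For (S1), note that $g$ acts on $I^k/I^{k+1}$ by $\chi(g)^k$. For (S2) and (S3), use the operator identities $ghg^{-1}h^{-1}-1=[g-1,h-1]g^{-1}h^{-1}$ and $g^p-1=(g-1)^p$. Property (S4) follows from (5).

We have $S_\psi(1)=\psi \bmod p$ and $[S_\psi,S_{\psi'}]=S_{\{\psi,\psi'\}}$. Since $\mathcal D_n$ is a summand of $L_n$, the map $\psi\mapsto S_\psi$ embeds the Lie algebra $\mathcal D/p\mathcal D$ in $\mathrm{End}(A)$.

### 3.2 The criterion

**Proposition 3.1.** *Let $\gamma\in GT_p$ have level $\ge d$, with $\chi(\gamma)$ a topological generator of $1+q\mathbb Z_p$. Let $\sigma_m\in GT^m$ for $m\in M$. Suppose that the operators*
$$\Gamma=s_d(\gamma),\qquad\Sigma_m=s_m(\sigma_m)\quad(m\in M)$$
*freely generate an associative subalgebra of $\mathrm{End}(A)$. Let $G$ be the closed subgroup generated by $\gamma$ and the $\sigma_m$, and put $G^n=G\cap GT^n$. Then:*

1. *$\mathrm{lt}_n(G^n)=\mathcal D_n\otimes\mathbb Z_p$ for all $n$.*
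2. *$\mathcal D\otimes\mathbb Z_p$ is free on one generator in each odd degree $\ge3$.*
3. *$G=\chi^{-1}(1+q\mathbb Z_p)$, and $G$ is free pro-$p$ on $\gamma$ and the $\sigma_m$.*

*Proof.* Define $\Sigma_n$ for every odd $n\ge3$ by the recursion $\Sigma_{n+d}=[\Gamma,\Sigma_n]$. By Lazard elimination [Re, Chapter 0], these operators freely generate a graded Lie algebra $\mathfrak n$. Thus $\dim\mathfrak n_n=r_n$.

We prove by induction on $n$ that
$$\mathfrak n_n\subset s_n(G^n).\tag{6}$$

First observe that (6) implies assertion 1 in degree $n$. The space $s_n(G^n)$ lies in the image of $\mathcal D_n/p\mathcal D_n$, whose dimension is at most $r_n$ by Input 2. So (6) forces
$$\mathfrak n_n=s_n(G^n)\cong\mathcal D_n/p\mathcal D_n.\tag{7}$$
Since $\mathrm{lt}_n(G^n)$ is a $\mathbb Z_p$-submodule of $\mathcal D_n\otimes\mathbb Z_p$, Nakayama's lemma gives equality.

Now assume (6) in all degrees below $n$. By (S2) and $[G^i,G^j]\subset G^{i+j}$, the space $s_n(G^n)$ contains all brackets of degree $n$ in $\mathfrak n$. It remains to realize $\Sigma_n$ when $n$ is odd. This is clear for $n\in M$, so let $n=m+d$ with $m\ge3$.

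Choose $\sigma\in G^m$ with symbol $\Sigma_m$, and put $\tau=\gamma\sigma\gamma^{-1}\sigma^{-1}$. Then $\tau$ has level $\ge n$ and $s_n(\tau)=\Sigma_n$. It lies in $G^m$, but perhaps not in $G^n$. We correct it one degree at a time.

Suppose $\tau\in G^j$ with $m\le j<n$. Since $s_j(\tau)=0$, the leading term $\mathrm{lt}_j(\tau)$ is divisible by $p$ in $L_j\otimes\mathbb Z_p$, and hence in $\mathcal D_j\otimes\mathbb Z_p$. By assertion 1 in degree $j$, there is $\nu\in G^j$ with $\mathrm{lt}_j(\tau)=p\,\mathrm{lt}_j(\nu)$. Then $\tau\nu^{-p}\in G^{j+1}$. By (S3), the element $\nu^p$ has level at least
$$pj\ge pm\ge m+3(p-1)>m+d=n.$$
So replacing $\tau$ by $\tau\nu^{-p}$ does not change its symbol in degree $n$. After finitely many steps $\tau\in G^n$. This proves (6) and assertion 1.

By (7), $\mathcal D/p\mathcal D\cong\mathfrak n$. Homogeneous lifts of the $\Sigma_n$ generate $\mathcal D\otimes\mathbb Z_p$ by Nakayama's lemma. They generate it freely because $\operatorname{rank}\mathcal D_n=r_n$. This is assertion 2.

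Assertion 1 gives $GT^n=G^n\cdot GT^{n+1}$ for all $n$. As $G$ is closed, it contains $GT^3=\ker\chi$. Hence $G=\chi^{-1}(1+q\mathbb Z_p)$, which is a pro-$p$ group.

Finally, let $\Phi$ be the free pro-$p$ group on the letters $\gamma,\sigma_m$. Its completed group algebra over $\mathbb F_p$ is the algebra of noncommutative power series in $\gamma-1$ and the $\sigma_m-1$, and it acts on $\hat A$. Give these variables weights $d$ and $m$. The lowest-weight part of a nonzero series acts on $A$ as a nonzero polynomial in $\Gamma$ and the $\Sigma_m$, hence as a nonzero operator. So $\Phi$ acts faithfully, and $\Phi\to G$ is an isomorphism. ∎

## 4. The Galois elements

For odd $p$, put $\zeta=e^{2\pi i/p}$. For $\eta\in K^\times$, let $\kappa_\eta:G_K\to\mathbb F_p$ be the Kummer character, defined by $\sigma(\eta^{1/p})=\zeta^{\kappa_\eta(\sigma)}\eta^{1/p}$. Put
$$\eta_m=\prod_{a=1}^{p-1}(1-\zeta^a)^{a^{m-1}}.$$
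The next lemma is a mod $p$ form of Ihara's formula for the Soulé characters. We give the proof because we also need it for $m=p-1$.

**Lemma 4.1.** *Let $p$ be odd and $2\le m\le p$. Suppose $\sigma\in G_K$ has level $\ge m$. Then the coefficient of $x^{m-1}y$ in $f_\sigma\in\hat A$ is $\pm\kappa_{\eta_m}(\sigma)/(m-1)!$.*

*Proof.* Let $H$ be the kernel of $F\to\mathbb Z/p$, where $X\mapsto1$ and $Y\mapsto0$. It is free on $X^p$ and the $X^aYX^{-a}$ with $0\le a<p$. It contains $f_\sigma$. Let $k_a\in\mathbb F_p$ be the exponent sum of $X^aYX^{-a}$ in $f_\sigma$. Modulo $x^p$ and the words containing $y$ at least twice,
$$f_\sigma\equiv1+\sum_ak_a(1+x)^a\,y\,(1+x)^{-a}.$$
So for $j<p$ the coefficient of $x^jy$ is $\sum_ak_a\binom aj$. It vanishes for $j<m-1$. For $j=m-1$ it therefore equals $\sum_ak_aa^{m-1}/(m-1)!$.

To compute the $k_a$, recall how $f_\sigma$ acts on algebraic functions of $t$ [I3]. One applies $\sigma^{-1}$ to the Puiseux coefficients at $0$, continues along the interval $(0,1)$, applies $\sigma$ to the Puiseux coefficients at $1$, and continues back.

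For $a\ne0$, apply this to $u_a=(1-\zeta^at^{1/p})^{1/p}$. Its expansion at $0$ has coefficients in $K$. Its expansion at $1$ is $(1-\zeta^a)^{1/p}$ times a series with coefficients in $K$. Hence $f_\sigma$ multiplies $u_a$ by $\zeta^{\kappa_{1-\zeta^a}(\sigma)}$.

On the other hand, $H$ is the fundamental group of $\mathbb P^1\setminus(\{0,\infty\}\cup\mu_p)$ with coordinate $t^{1/p}$. The only finite branch point of $u_a$ is $\zeta^{-a}$. Thus $k_{\pm a}=\pm\kappa_{1-\zeta^a}(\sigma)$, where the two signs depend only on orientation conventions and not on $a$. Substituting gives the formula. ∎

**Proposition 4.2.** *Let $p\in\{2,3,5\}$. There are Galois elements $\gamma$ of level $\ge d$ and $\sigma_m\in GT^m$ for $m\in M$, such that:*

* *$\chi(\gamma)$ topologically generates $1+q\mathbb Z_p$;*
* *if $S$ is one of their symbols $\Gamma,\Sigma_m$, of degree $n$, then $S(1)$ is a Lie polynomial in which $x^{n-1}y$ has nonzero coefficient.*

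*Proof.* **The prime 2.** Choose $\gamma$ with $\chi(\gamma)=5$. Then $\gamma$ has level $\ge2$. Write $f_\gamma\equiv[X,Y]^k \bmod F^{(3)}$.

Modulo $F^{(3)}$, each of the three factors $f$ in (II) equals $[X,Y]^k$, and $Z^2Y^2X^2=[X,Y]^{\pm3}$. So $k=\pm1$, and $\Gamma(1)=[x,y]$.

Complex conjugation $c$ has level $\ge1$. Its symbol is the derivation $\Theta$ given by $x\mapsto x^2$, $y\mapsto y^2$. Put $\sigma_3=c\gamma c^{-1}\gamma^{-1}$, which lies in $\ker\chi=GT^3$. By (S2),
$$\Sigma_3(1)=\Theta([x,y])=[x^2,y]+[x,y^2]=[x+y,[x,y]].$$

**The element $\gamma$ for odd $p$.** Every element of $G_K$ has level $\ge1$. The character $\kappa_\zeta=(\chi-1)/p \bmod p$ is nonzero and invariant under conjugation by $G_{\mathbb Q}$.

Suppose it vanished on all elements of level $\ge p-1$. It would then induce a nonzero invariant character on a graded piece of the level filtration of $G_K$, in some degree $1\le n<p-1$. This is impossible, because by (S1) conjugation acts on that piece by $\chi^n\not\equiv1$.

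So there is $\gamma$ of level $\ge p-1$ with $\kappa_\zeta(\gamma)\ne0$. Then $\chi(\gamma)$ generates $1+p\mathbb Z_p$.

The element $\Gamma(1)$ is the leading term of a group element, so it is primitive in $A$. Its degree is less than $p$, so it is a Lie polynomial. Pair $a$ with $-a$ in $\eta_{p-1}$ and use $(1-\zeta^a)/(1-\zeta^{-a})=-\zeta^a$. This gives $\eta_{p-1}\equiv\zeta^{(p-1)/2}$ modulo $p$-th powers. By Lemma 4.1 the required coefficient is nonzero.

**The elements $\sigma_m$ for $p=3,5$.** Modulo $p$-th powers, $\eta_p\equiv p$. For $p=5$ we also have
$$\eta_3\equiv\frac{|1-\zeta|^2}{|1-\zeta^2|^2}=\Big(\frac{1+\sqrt5}2\Big)^{-2}.$$
Let $\eta$ be one of these positive real numbers. It is not a $p$-th power in $\mathbb Q(\eta)$, so its real $p$-th root generates a non-normal extension of $\mathbb Q(\eta)$. That root therefore lies in no abelian extension of $\mathbb Q$. Hence, for $m\in M$, the character $\kappa_{\eta_m}$ is nonzero on $N=G_{\mathbb Q(\mu_{p^\infty})}$.

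The group $N$ maps into $GT^3$. So we can choose $\sigma_3\in N$ with $\kappa_{\eta_3}(\sigma_3)\ne0$.

For $p=5$, let $N^n\subset N$ be the preimage of $GT^n$. Conjugation by $g\in G_{\mathbb Q}$ multiplies $\kappa_5$ by $\chi(g)$. By (4) it acts on $N^3/N^4$ and $N^4/N^5$ by $\chi(g)^3$ and $\chi(g)^4$. Neither of these characters is congruent to $\chi$ modulo 5. So $\kappa_5$ is nonzero on $N^5$, and we choose $\sigma_5\in N^5$ outside its kernel.

Lemma 4.1 and (S4) finish the proof. ∎

We need one more property of the symbols.

**Lemma 4.3.** *If a Galois element $g$ has level $\ge n$, then the derivation $D$ in (5) satisfies $D(z^q)=[z^q,\phi']$ for some $\phi'\in A$.*

*Proof.* Put $\tilde z=Z-1$. Its leading term is $z$, and $\hat A=\mathbb F_p\langle\langle x,\tilde z\rangle\rangle$. By Input 1, for some unit $h$,
$$g(\tilde z)=h^{-1}e(\tilde z)h,\qquad e(t)=(1+t)^{\chi(g)}-1=t+\varepsilon t^{n+1}+\cdots.$$
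Multiply $h$ on the left by $(h|_{x=0})^{-1}$, which commutes with $e(\tilde z)$. We may then assume that every word in $h-1$ contains $x$.

If $h\ne1$, the lowest term $h_k$ of $h-1$ does not commute with $\tilde z$, and
$$g(\tilde z)\equiv e(\tilde z)+[\tilde z,h_k] \bmod I^{k+2}.$$
The level condition forces $k\ge n$. So in all cases $D(z)=\varepsilon z^{n+1}+[z,\phi']$ for some $\phi'$. The claim follows because $q=0$ in $\mathbb F_p$. ∎

## 5. Weights 3 and 5

Put $\partial=\mathrm{ad}_x$ and $y_i=\partial^iy$. The $y_i$ freely generate an associative algebra, which contains every homogeneous Lie polynomial of degree $\ge2$. The **length** of a word in the $y_i$ is its number of letters.

The following formulas are classical. We derive them because the argument depends on their exact coefficients.

**Lemma 5.1.** *Every element of $\mathfrak{grt}_1$ of degree 3 or 5 is a multiple of, respectively,*
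$$\psi_3=y_2+[y_0,y_1],$$
$$\psi_5=y_4+2[y_0,y_3]+\tfrac12[y_1,y_2]+(\text{length}\ge3).$$

*Proof.* Put $C=[x,y]$. A Lie polynomial of degree 3 is $[\ell,C]$ with $\ell$ linear. Equation (1) forces $\ell$ to be a multiple of $x+y$.

For a commutative cubic $P(x,y)$, let $\langle P\rangle$ be the symmetrized polynomial in $\mathrm{ad}_x$ and $\mathrm{ad}_y$. Every Lie polynomial of degree 5 is uniquely of the form $\langle P\rangle C+[[\ell,C],C]$ with $\ell$ linear. This expression is compatible with linear changes of variables.

Equation (1) says that $P$ is symmetric and $\ell$ is antisymmetric. The symmetric cubics are spanned by $z^3$ and $xyz$, and both have cyclic sum $3xyz$. So by (2), $P$ is a multiple of $xyz-z^3$. Thus
$$\psi=\alpha\,\langle(x+y)(x^2+xy+y^2)\rangle C+\beta\,[[x-y,C],C],$$
$$\psi(z,y)=\alpha\,\langle x^3+x^2y+xy^2\rangle C-\beta\,[[x+2y,C],C].$$
Direct expansion gives $\langle x^2y\rangle C=[y_0,y_3]+\tfrac23[y_1,y_2]$.

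By (3) with $x$ and $z$ exchanged, $[y_0,\psi(z,y)]$ lies in $\partial(L\otimes\mathbb Q)$. Put
$$U=[y_0,[y_0,y_3]],\qquad V=[y_0,[y_1,y_2]],\qquad W=[y_1,[y_0,y_2]].$$
These are linearly independent. The length 3 part of $[y_0,\psi(z,y)]$ is $\alpha U+(\tfrac23\alpha+\beta)V$. The image of $\partial$ in this degree and length is spanned by
$$\partial[y_0,[y_0,y_2]]=U+V+W,\qquad\partial[y_1,[y_1,y_0]]=V-2W.$$
Hence $\tfrac23\alpha+\beta=\tfrac32\alpha$, that is, $\beta=\tfrac56\alpha$. For $\alpha=1$, the length 2 part of $\psi$ is
$$2\langle x^2y\rangle C+\tfrac56[y_2,y_1]=2[y_0,y_3]+\tfrac12[y_1,y_2].\qquad∎$$

## 6. Freeness

Call a family of operators **free at a vector $v$** if the monomials in these operators send $v$ to linearly independent vectors. Such a family freely generates an associative algebra.

**Theorem 6.1.** *For $p\in\{2,3,5\}$, the symbols $\Gamma$ and $\Sigma_m$ $(m\in M)$ of Proposition 4.2 are free at $1\in A$.*

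We use two reductions.

* **(R1)** It suffices to prove freeness at the image of $v$ in a stable subquotient.
* **(R2)** Suppose the space is graded and $v$ is homogeneous. Suppose each operator $S$ is a homogeneous operator $S^0$ plus terms of higher degree. Then it suffices to prove that the $S^0$ are free at $v$.

For (R2), take a linear relation and keep the monomials of least total degree. This gives a relation among the $S^0$. Multiplying operators by nonzero scalars also has no effect on freeness.

*Proof of Theorem 6.1.*

**Step 1. The quotient $R=A/(x^q,z^q)$.**

The algebra $A$ is the Ore extension $\mathbb F_p\langle y_0,y_1,\dots\rangle[x;\partial]$. Since $[x^q,w]=\partial^qw$, the ideal $(x^q)$ contains $y_i$ for all $i\ge q$.

Let $T'=\mathbb F_p\langle y_0,\dots,y_{q-1}\rangle$, with $\partial y_{q-1}=0$. The derivation $\partial^q$ vanishes on $T'$, so $x^q$ is central in $T'[x;\partial]$. Hence
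$$A/(x^q)=T'[x;\partial]/(x^q),$$
which is a free left $T'$-module on $1,x,\dots,x^{q-1}$.

Put $\rho=(x+y)^q-x^q$. By Jacobson's formula, applied twice if $q=4$,
$$\rho=y_{q-1}+\rho_2+\rho_3+\cdots,$$
where $\rho_k$ is a combination of words of length $k$ in $y_0,\dots,y_{q-2}$. In $A/(x^q)$ the element $\rho$ commutes with $x+y$, so $\partial\rho=[\rho,y_0]$. Therefore $\partial$ descends to
$$T=T'/(\rho)=\mathbb F_p\langle y_0,\dots,y_{q-2}\rangle,$$
and $R=T[x;\partial]/(x^q)$. In particular the free algebra $T$ embeds in $R$.

For odd $p$ we will need $\rho_2$. The identity $\frac{d}{dt}(x+ty)^p=\mathrm{ad}_{x+ty}^{\,p-1}(y)$ gives
$$2\rho_2=\sum_{i=0}^{p-2}\partial^{\,p-2-i}[y_0,y_i].$$
The right side is $[y_0,y_1]$ for $p=3$, and $3[y_0,y_3]+2[y_1,y_2]$ for $p=5$. So in $T$, modulo length $\ge3$,
$$y_2\equiv[y_0,y_1]\quad(p=3),\qquad y_4\equiv[y_0,y_3]-[y_1,y_2]\quad(p=5).\tag{8}$$

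**Step 2. The symbols act on $T$.**

Let $S(w)=\phi w+D(w)$ be one of our symbols. In (5) we have $\varepsilon=0$, unless $p$ is odd and $S=\Gamma$. In that case $n+1=p=q$. So always $D(x)\in(x^q)$.

Together with Lemma 4.3, this shows that $S$ and $D$ descend to $R$. There $D$ kills $x$, so it commutes with $\partial$. Since $\phi$ is a Lie polynomial of degree $\ge2$, its image lies in $T$. Thus
$$D(y_i)=\partial^i\big(\varepsilon y_0^p+[y_0,\phi]\big)\in T,$$
and $S$ preserves $T$. By (R1) we may work in $T$.

**Step 3. Leading parts for the length grading.**

On $T$, the derivation $\partial$ equals $\partial_0$ plus terms that increase length, where
$$\partial_0y_i=y_{i+1}\quad(i<q-2),\qquad\partial_0y_{q-2}=0.$$
Let $\phi_0$ be the part of lowest length of the image of $\phi$ in $T$. Proposition 4.2, Lemma 5.1 and (8) give the following values of $\phi_0$, up to nonzero scalars.

| $p$ | letters of $T$ | $\Gamma$ | $\Sigma_3$ | $\Sigma_5$ |
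|---|---|---|---|---|
| 2 | $y_0,y_1,y_2$ | $y_1$ | $y_2$ | |
| 3 | $y_0,y_1$ | $y_1$ | $[y_0,y_1]$ | |
| 5 | $y_0,y_1,y_2,y_3$ | $y_3$ | $y_2$ | $[y_0,y_3]-[y_1,y_2]$ |

Only the two entries of length 2 need a calculation. For $p=3$ we get $\psi_3\equiv2[y_0,y_1]$. For $p=5$, where $3=\tfrac12$, we get
$$\psi_5\equiv3[y_0,y_3]-\tfrac12[y_1,y_2]=\tfrac12\big([y_0,y_3]-[y_1,y_2]\big).$$

The leading part of $S$ is
$$S^0(w)=\phi_0w+D^0(w),\qquad D^0(y_i)=\partial_0^{\,i}[y_0,\phi_0].$$
The term $\varepsilon y_0^p$ does not contribute. When it is present it has length $p\ge3$, while $[y_0,\phi_0]$ has length 2. By (R2) it suffices to treat the $S^0$.

Write $R_u$ for right multiplication by $u$. If $\partial_0\phi_0=0$, then $D^0(w)=[w,\phi_0]$ for all $w$. So
$$\partial_0\phi_0=0\quad\Longrightarrow\quad S^0=R_{\phi_0}.\tag{9}$$
Note also that every $S^0$ preserves the two-sided ideal $(y_0)$.

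**Step 4. The case $p=2$.**

By (9), $\Sigma_3^0=R_{y_2}$. For $\Gamma^0$, the derivation $D^0$ is
$$y_0\mapsto[y_0,y_1],\qquad y_1\mapsto[y_0,y_2],\qquad y_2\mapsto[y_1,y_2].$$
Modulo $(y_0)$, and in characteristic 2, this is $w\mapsto[w,y_1]$. So on $\mathbb F_2\langle y_1,y_2\rangle$ the two operators are $R_{y_1}$ and $R_{y_2}$. They are free at 1.

**Step 5. The case $p=3$.**

Both $y_1$ and $[y_0,y_1]$ are killed by $\partial_0$. By (9) the operators are $R_{y_1}$ and $R_{[y_0,y_1]}$.

In the lexicographic order with $y_0>y_1$, the leading words of $y_1$ and $[y_0,y_1]$ are $y_1$ and $y_0y_1$. Distinct products of these two words are distinct words. So the operators are free at 1.

**Step 6. The case $p=5$.**

Both $y_3$ and $[y_0,y_3]-[y_1,y_2]$ are killed by $\partial_0$. So $\Gamma^0$ and $\Sigma_5^0$ are the corresponding right multiplications. For $\Sigma_3^0$, the derivation $D^0$ is
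$$y_0\mapsto[y_0,y_2],\qquad y_1\mapsto[y_1,y_2]+[y_0,y_3],$$
$$y_2\mapsto2[y_1,y_3],\qquad y_3\mapsto2[y_2,y_3].$$

Pass to the quotient by $(y_0)$, and rename $y_1,y_2,y_3$ as $a,b,c$. Apply (R2) again, now to the degree in $a$. Up to nonzero scalars, we are left with three operators on $\mathbb F_5\langle a,b,c\rangle$:
$$R_c,\qquad R_{[b,a]},\qquad B:w\mapsto bw+E(w).$$
Here $E$ is the derivation
$$a\mapsto-[b,a],\qquad b\mapsto0,\qquad c\mapsto2[b,c].$$

Put $a_j=\mathrm{ad}_b^{\,j}a$ and $c_j=\mathrm{ad}_b^{\,j}c$. Since $[B,R_u]=R_{E(u)}$, we have
$$\mathrm{ad}_B^{\,j}R_c=2^jR_{c_j},\qquad\mathrm{ad}_B^{\,j}R_{[b,a]}=(-1)^jR_{a_{j+1}},\qquad B^k(1)=b^k.$$

By Lazard elimination, the free associative algebra on three letters $\xi,\eta,\beta$ has a basis consisting of the elements $w\beta^k$. Here $k\ge0$ and $w$ is a word in the $\mathrm{ad}_\beta^{\,j}\xi$ and $\mathrm{ad}_\beta^{\,j}\eta$.

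Substitute $(\xi,\eta,\beta)=(R_c,R_{[b,a]},B)$ and apply the result to 1. The basis element $w\beta^k$ gives a nonzero multiple of $b^kw'$, where $w'$ is the corresponding word in the $c_j$ and $a_{j+1}$, read backwards. By Lazard elimination in $\mathbb F_5\langle a,b,c\rangle$, the elements $b^kw'$ are linearly independent. So the three operators are free at 1. ∎

## 7. Proofs of the main results

Let $p\in\{2,3,5\}$. By Theorem 6.1, Proposition 3.1 applies to the Galois elements of Proposition 4.2.

**Proof of Theorem B.** The group $G$ of Proposition 3.1 lies in the Galois image. So the theorem follows from assertions 1 and 2 of that proposition. ∎

**Proof of Theorem A.** The Galois image contains $G=\chi^{-1}(1+q\mathbb Z_p)$, and the cyclotomic character maps $G_{\mathbb Q}$ onto $\mathbb Z_p^\times$. So $\mathrm{Ih}_p$ is surjective.

Its kernel lies in the pro-$p$ group $P=\mathrm{Gal}(\Omega_p/K)$. The field $K$ has class number one and a single prime above $p$. By Kummer theory, the Frattini quotient of $P$ is dual to $\mathcal O_K[1/p]^\times\otimes\mathbb F_p$. By Dirichlet's unit theorem this space has dimension $d/2+1$.

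So $P$ is generated by $d/2+1$ elements. It surjects onto $G$, which is free pro-$p$ of rank $|M|+1=d/2+1$. A surjective endomorphism of a finitely generated profinite group is bijective. Hence $P\to G$ is an isomorphism, and $\mathrm{Ih}_p$ is injective.

For odd $p$, the extension $1\to G\to GT_p\to\mathbb F_p^\times\to1$ splits by the Schur–Zassenhaus theorem.

For $p=2$, map the free pro-2 product $\mathbb Z/2*\mathbb Z_2$ to $GT_2$ by sending its generators to complex conjugation $c$ and to $\gamma$. The kernel of the projection to $\mathbb Z/2$ is generated by two elements, whose images are $\gamma$ and $c\gamma c^{-1}=\sigma_3\gamma$. These freely generate $G$. Since $G$ has index 2 in $GT_2$ and $c\notin G$, the map is an isomorphism. ∎

**Proof of Corollary C.** The presentations in [BHR, Lemmas 7.1 and 7.4] describe maps from $\mathsf{PaRB}$ to any operad in groupoids. So the proofs of [BHR, Propositions 7.3 and 7.7] apply with $\mathbb Z_p$ in place of $\hat{\mathbb Z}$. They identify the object-fixing automorphisms of $\mathsf{PaRB}_p$ with $GT_p$.

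The operad of objects is free on one binary operation, and the groupoid in arity 2 is connected. Hence every self-equivalence is homotopic to one that fixes the objects, as in [BHR, Proposition 7.8]. A self-equivalence that fixes the objects is an automorphism.

The vertex group in arity 3, modulo its centre, is $F$. Homotopic automorphisms induce the same outer automorphism of $F$, and $GT_p\to\mathrm{Out}(F)$ is injective by §2.1. So the group of automorphisms up to homotopy is $GT_p$. Now apply Theorem A. ∎

**Proof of Corollary D.** Each of $\Omega_2,\Omega_3,\Omega_5$ meets the compositum of the other two in a field unramified at every finite prime. By Minkowski's theorem that field is $\mathbb Q$. So $G_{\mathbb Q}$ surjects onto the product of the three Galois groups, which is $GT_2\times GT_3\times GT_5$ by Theorem A. This map factors through $\widehat{GT}$.

The monodromy of a dessin of the stated kind factors through the product of the pro-2, pro-3 and pro-5 completions of the free group of rank 2. So the action of $g\in\widehat{GT}$ on such dessins depends only on its image in $GT_2\times GT_3\times GT_5$. Choose $\sigma$ with the same image. ∎

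### Two remarks

**Denominators.** For odd $m\ge3$, let $N_m$ be the least positive coefficient of $x^{m-1}y$ in an element of $\mathcal D_m$. Put $k=\lfloor(m-3)/(p-1)\rfloor$. For odd $p$ satisfying Vandiver's conjecture, Sharifi [Sh, §2] proved
$$v_p(N_m)\le v_p((kp)!)-v_p((m-1)!),$$
with equality if $\mathfrak g^{(p)}_m=\mathcal D_m\otimes\mathbb Z_p$. By Theorem B, equality holds for every odd $m\ge3$ when $p=3$ or $5$.

**Larger primes.** Proposition 3.1 holds for every prime. For odd $p$ it reduces surjectivity to the freeness of $(p+1)/2$ operators of degree at most $p$. Ihara's congruence shows that this freeness fails for $p=691$. I do not know whether it holds for all regular primes.
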